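\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\Graphs}{\mathcal{G}}
\newcommand{\Energy}{\mathcal{E}}
\newcommand{\Forests}{\mathcal{F}}
\newcommand{\Trees}{\mathcal{T}}
\newcommand{\Uni}{\mathcal{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Topological recursion for mixing times of flips]{Topological
recursion for mixing times of flips on triangulated surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the flip walk on triangulations of the sphere mixes in
polynomial time. The same holds on all closed oriented surfaces, as long
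as either the genus or the number of vertices is bounded. The proof uses
edge twists on the dual ribbon graphs to obtain recursive inequalities
for the spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random flips of edges have been used to simulate two-dimensional quantum
gravity since the work of Kazakov, Kostov and Migdal \cite{KKM}. One
picks an edge of a triangulated surface and replaces it by the other
diagonal of the quadrilateral around it. The resulting walk converges to
the uniform distribution, but little is known about its speed. On the
sphere with $n$ vertices, Budzinski \cite{Bud} proved that the mixing
time is at least of order $n^{5/4}$. To our knowledge, the problem of
finding a polynomial upper bound (see \cite{Bud, CS20}) has remained
open, on the sphere and on every other closed surface.

In this paper we solve that problem for oriented surfaces. We consider
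rooted triangulations of genus $g$ with $n$ vertices, with loops and
multiple edges allowed as in \cite{Bud}. The number of triangles is
\begin{equation*}
  N = 4g - 4 + 2n .
\end{equation*}Let $\tmix(g,n)$ be the total variation mixing time of the flip walk,
from the worst starting point.

\begin{theorem}\label{thm:Main}
There is an absolute constant $A$ such that, for all $g \geq 0$ and
$n \geq 1$ with $N \geq 6$,
\begin{equation*}
  \tmix(g,n) \leq N^{A(1 + \min(g,n))}.
\end{equation*}
\end{theorem}

Thus the walk mixes in polynomial time on the sphere and on each fixed
surface. It also mixes in time polynomial in the genus when the number of
vertices is fixed, for instance on one-vertex triangulations.

The main idea comes from the computation of Kontsevich's symplectic
volumes by Bennett, Cochran, Safnuk and Woskoff \cite{BCSW}. They twist
the ends of one edge of a ribbon graph around the boundary of the
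remaining graph. This torus action is only locally defined, but its
quotient consists of ribbon graphs of a simpler type, and a recursion for
volumes follows. We use the same construction to compare Dirichlet forms.
A twist is a long sequence of flips, yet every graph along the way
remembers the quotient graph, up to the choice of one edge. So twists can
serve as canonical paths at polynomial cost.

From this we deduce that \emph{any} bounded surgery which preserves $g$
and $n$ can be carried out by flips at polynomial cost, with an exponent
independent of $g$ and $n$ (Theorem~\ref{thm:Local}). This leads to a
recursion for the Poincar\'e constant $P_{g,n}$ of the flip graph, which
is defined in Section~\ref{sect:Poincare}.

\begin{theorem}\label{thm:Recursion}
For an absolute constant $A$, the Poincar\'e constants satisfy
\begin{align}
  P_{g,n} &\leq N^A (1 + P_{g,n-1}), \label{eq:RecBoundary} \\
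  P_{g,n} &\leq N^A (1 + P_{g-1,n+2}), \label{eq:RecGenus}
\end{align}
whenever triangulations of both types exist, together with the initial
conditions
\begin{align}
  P_{0,n} &\leq N^A, \label{eq:BaseSphere} \\
  P_{g,1} &\leq N^A. \label{eq:BaseOne}
\end{align}
\end{theorem}

The closest earlier results are those of Caraceni and Stauffer
\cite{CS20}, who bounded the relaxation time of flips on planar
\emph{quadrangulations} by $O(n^{11/2})$, and of Caraceni \cite{Car} on
edge rotations in general planar maps. Growth schemes for
$2p$-angulations and simple triangulations of the sphere, of the kind
used in those arguments, are constructed in \cite{CS23}. For
triangulations of a convex polygon, polynomial mixing is due to Molloy,
Reed and Steiger \cite{MRS} and McShine and Tetali \cite{MT}, with better
exponents in \cite{EF, AFST}. In positive genus the flip graph is known
to be connected \cite{Hat}, and its diameter is estimated in \cite{DP}.

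Several other ideas in the proof are borrowed. We follow \cite{CS20} in
comparing planar flips with a chain on trees, by the method of
\cite{DSC}. Our trees are the mobiles of Bouttier, Di Francesco and
Guitter \cite{BDG}. The chain we run on them combines Aldous's leaf moves
\cite{Ald}, which rest on R\'emy's insertion \cite{Rem}, with Joyal's
proof of Cayley's formula \cite{Joy}. Cutting and regluing along extremal
geodesics is in the tradition of \cite{BG, Bet}. The case $n=1$ relies on
a bijection of Chapuy \cite{Cha10, Cha11}.

We should point out the limits of the result. The constant $A$ is
effective but large, and we make no attempt to optimize it. The bound is
not polynomial when $g$ and $n$ both grow. We also do not treat the
variants of the walk in which loops or multiple edges are forbidden.

Here is the plan of the paper. Section~\ref{sect:Background} fixes
notation and states the results we quote. In
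Section~\ref{sect:LocalStructure} we study edge twists and prove the
comparison between surgeries and flips.
Section~\ref{sect:RecursionFormula} derives \eqref{eq:RecBoundary} and
\eqref{eq:RecGenus}. The two initial conditions are proved in
Sections~\ref{sect:GenusZero} and~\ref{sect:OneBoundary}.

\section{Background}
\label{sect:Background}

Throughout, \emph{bounded} means bounded independently of $g$ and $n$. If
a statement has a parameter $c$, the bound may depend on $c$. The letter
$A$ denotes a bounded exponent, which may change from line to line. Since
$N \geq 2$, bounded factors can be absorbed into $N^A$.

\subsection{Ribbon graphs and triangulations}

We work mostly with the duals of triangulations. These are trivalent
ribbon graphs, that is, finite trivalent graphs in which the three
half-edges at every vertex are cyclically ordered. Such a graph thickens
to an oriented surface, whose boundary components we call its
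\emph{boundaries}. They correspond to the vertices of the triangulation.
Every edge has two \emph{sides}, each lying on a boundary.

Unless stated otherwise, \emph{graph} means trivalent ribbon graph,
possibly disconnected, considered up to isomorphism. Boundaries are not
labeled. Let $\Graphs_{g,n}$ be the set of connected graphs of genus $g$
with $n$ boundaries. Its elements have $N$ vertices. A \emph{lollipop} is
a loop together with the third edge at its vertex, called its stem.

Let $\{h,h'\}$ be an edge which is not a loop, with cyclic orders
$(h,a,b)$ and $(h',c,d)$ at its ends. A \emph{flip} of this edge replaces
these orders by $(h,b,c)$, $(h',d,a)$, or by $(h,d,a)$, $(h',b,c)$. The
two choices give isomorphic graphs. A flip preserves $g$ and $n$.

A \emph{root} is a distinguished half-edge. One step of the \emph{flip
walk} on rooted graphs picks an edge uniformly, and performs one of its
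two flips with equal probability. Nothing happens if the edge is a loop.
The transition matrix is symmetric, so the uniform measure is reversible.

We will need a coarse way of comparing graphs.

\begin{definition}
The \emph{distance} $d(\Gamma,\Gamma')$ is the least $c$ such that
$\Gamma$ and $\Gamma'$ become isomorphic after deleting at most $c$
vertices from each. A vertex is deleted together with its half-edges, and
their partners are left loose.
\end{definition}

The triangle inequality is immediate. The word distance, applied to
graphs, will never refer to the number of flips. A graph at bounded
distance from $\Gamma$ is specified by a bounded set of vertices of
$\Gamma$ and one of a bounded number of ways to complete what remains.
Hence, if $\Gamma$ has $O(N)$ vertices and $c$ is bounded,
\begin{equation}\label{eq:Ball}
  \#\{\Gamma' \,|\, d(\Gamma,\Gamma') \leq c\} \leq N^A .
\end{equation}
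The same count applies to rooted graphs and to graphs with leaves.

\subsection{Poincar\'e constants}
\label{sect:Poincare}

For a real function $f$ on a finite set $X$, put
\begin{equation*}
  V_X(f) = \min_{a \in \RR} \sum_{x \in X} (f(x)-a)^2 .
\end{equation*}
For $X = \Graphs_{g,n}$, let $\Energy(f)$ be the sum of
$(f(\Gamma)-f(\Gamma'))^2$ over the unordered pairs related by a flip.
The \emph{Poincar\'e constant} $P_{g,n}$ is the least $P \geq 0$ such
that $V_{\Graphs_{g,n}}(f) \leq P\,\Energy(f)$ for all $f$.

Suppose that each pair in a family $\Pi$ is joined by a simple path of at
most $L$ flips, and that no graph lies on more than $K$ of these paths.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Paths}
  \sum_{(\Gamma,\Gamma') \in \Pi} (f(\Gamma)-f(\Gamma'))^2
  \leq KL\,\Energy(f).
\end{equation}
We call a path of flips \emph{confined} if it stays at bounded distance
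from its starting point. If distinct pairs are joined by confined paths,
we may take the paths to be simple, and then \eqref{eq:Ball} gives
$K, L \leq N^A$.

Two standard facts about reversible chains with uniform stationary measure
on $X$ will be used.
\begin{enumerate}
\item If all eigenvalues on functions of mean zero lie in
  $[-1+\gamma, 1-\gamma]$, then the mixing time is at most
  $\lceil \gamma^{-1}\log(4|X|) \rceil$ \cite[Theorem 12.4]{LP}.
\item Give $X$ the path metric of a connected adjacency relation. Suppose
  that single steps from any two adjacent states can be coupled so that
  their expected distance is at most $1-\gamma$. Then the spectral gap is
  at least $\gamma$. This combines the path coupling theorem of Bubley
  and Dyer with a theorem of Chen \cite[Theorems 14.6 and 13.1]{LP}.
\end{enumerate}

\subsection{Mobiles}
\label{sect:Mobiles}

Let $M$ be a connected triangulation, \emph{pointed} at a vertex $o$. The
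\emph{height} of a vertex is the least number of edges in a path from it
to $o$. An edge is \emph{horizontal} if its ends have equal heights. Any
other edge, oriented from its higher end to its lower end, is called a
\emph{descent}. Every vertex other than $o$ is the origin of a descent.

Now suppose that $M$ is a sphere. Color the vertices other than $o$
white, and put a black vertex in each triangle. For each horizontal edge,
join the black vertices on its two sides by a \emph{flagged} edge. For
each descent, join its origin to the black vertex on its left, through
the corner which follows the descent counterclockwise.

A triangle with heights $(h,h,h)$ receives three flagged edges. A
triangle with heights $(h,h,h\pm1)$ receives one flagged edge and one
edge to a white vertex, and we give its black vertex the sign $\pm$.

Accordingly, define a \emph{mobile} to be a plane tree with black and
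white vertices, no two white vertices being adjacent, in which every
black vertex either has exactly three neighbors, all black, or has one
black neighbor, one white neighbor and a sign.

\begin{theorem}[Bouttier--Di Francesco--Guitter \cite{BDG}]
\label{thm:BDG}
For $n \geq 3$, this construction is a bijection from pointed
triangulations of the sphere with $n$ vertices to mobiles with $n-1$
white vertices.
\end{theorem}

This is the case of triangular faces in the bijection for arbitrary
planar maps. The signs record the labels of \cite{BDG} up to a common
shift. Around a white vertex, descents alternate with edges of the
mobile, so descents correspond to white corners of the mobile.

\subsection{Graphs with one boundary}
\label{sect:Chapuy}

Fix $g \geq 1$. For $0 \leq i \leq g$, let $\Uni_i$ be the set of
connected ribbon graphs of genus $i$ with one boundary, whose vertices
are trivalent except for $3(g-i)+1$ leaves. One leaf is the root. The
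others are numbered in the order in which the boundary visits them,
starting from the root. We may flip any edge joining two trivalent
vertices, and this does not change the numbering.

Let $i \geq 1$ and $\Lambda \in \Uni_{i-1}$, and let $\omega$ be a
$3$-element subset of $\{1, \ldots, 3(g-i+1)\}$. Merge the three leaves
with numbers in $\omega$ into one vertex. Exactly one of the two cyclic
orders at this vertex gives a graph with one boundary. We denote that
graph by $\Lambda[\omega] \in \Uni_i$.

\begin{theorem}[Chapuy \cite{Cha10, Cha11}]\label{thm:Chapuy}
Every element of $\Uni_i$ equals $\Lambda[\omega]$ for exactly $2i$ pairs
$(\Lambda,\omega)$.
\end{theorem}

The trees in $\Uni_0$ are dual to the triangulations of a convex
$(3g+1)$-gon. We quote from \cite{MRS, MT} that the flip walk on these
has spectral gap at least $(3g+1)^{-A}$.

\section{Local Structure}
\label{sect:LocalStructure}

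The goal of this section is to join any two nearby graphs of the same
type by a confined path. Until the end of the proof of
Theorem~\ref{thm:Local}, we allow a graph to have components which are
circles without vertices. They are ignored when measuring distance.

Let $h$ be a half-edge at a vertex $x$, and suppose that $h$ is not part
of a loop. Detach $h$ from $x$ and smooth the resulting bivalent vertex.
The edge of $h$ now dangles, and the place where it was attached is a
point on the boundary of the new graph. We call this point the
\emph{foot} of $h$. A \emph{twist} moves the foot along the boundary,
without going around the tip of the dangling edge, and attaches $h$
again. This is the combinatorial form of the circle actions of
\cite{BCSW}.

Each time the foot passes a trivalent vertex $y$, the graph changes by a
flip of the edge between the foot and $y$. Wherever the foot is placed,
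the graph is at bounded distance from the original one. Hence
\emph{a twist is a confined path of flips}.

A twist keeps the foot on one boundary. The following lemma allows a foot
to cross an edge.

\begin{lemma}\label{lem:Reversal}
Suppose that the boundary path which leaves a vertex $x$ along the
half-edge $h$ first returns to $x$ along $h$. Then the cyclic order at
$x$ can be reversed by a twist.
\end{lemma}
\begin{proof}
The hypothesis implies that $h$ is not part of a loop. Let $k$, $k'$ be
the other half-edges at $x$. If they form a loop, reversing the order
gives an isomorphic graph. Otherwise detach $k$, so that $h$ and $k'$
become parts of a single edge. The given path leads from one side of this
edge to the other. It does not run along the edge of $k$, because it does
not visit $x$ on the way. The foot of $k$ is at one end of the path, and
moving it to the other end reverses the order at $x$.
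\end{proof}

To \emph{add an edge} to a graph $\Delta$ means to attach the two ends of
a new edge at points on sides of $\Delta$. To \emph{add a lollipop} means
to attach its stem in the same way.

\begin{lemma}\label{lem:Classes}
Any two graphs belonging to the same one of the following classes are
joined by a confined path.
\begin{enumerate}
\item The graphs obtained from $\Delta$ by adding an edge between two
  given distinct components.
\item The graphs obtained from a connected $\Delta$ by adding a lollipop,
  or an edge with both feet on one boundary.
\item The graphs obtained from a connected $\Delta$ by adding an edge
  with feet on two distinct boundaries.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we concatenate twists which begin and end in the class. The
whole path therefore stays at bounded distance from $\Delta$.

(1) A twist moves either foot to any position on its boundary. The new
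edge is a bridge, so Lemma~\ref{lem:Reversal} applies at both of its
ends, and either foot can be moved to the opposite side of the edge on
which it stands. These two moves reach every side of the component.

(2) If both feet are on one boundary, twist one of them until it climbs
onto the new edge itself. This turns the edge into a lollipop. Its stem
joins $\Delta$ to a circle, and can be moved anywhere by (1).

(3) Suppose that the feet lie on boundaries $u \neq w$. Twists move them
freely on $u$ and $w$. Let $s$ be an edge of $\Delta$ with one side on
$w$ and the other on a boundary $w' \neq u$. Put the second foot on $s$,
creating a vertex $x$. The boundary path which leaves $x$ along the new
edge goes once around $u$ and comes back along the new edge. It does not
visit $x$ in between, since $u$ does not run along $s$. By
Lemma~\ref{lem:Reversal} we can move the foot from $w$ to $w'$.

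Thus the feet behave as two indistinguishable tokens on the connected
dual of $\Delta$, and either token can step to a vacant neighbor. To pass
from $\{u,w\}$ to any pair $\{u,w''\}$, follow a simple path from $w$ to
$w''$. If the path meets $u$, first move the token at $u$ on to $w''$,
and then bring the other token to $u$. So all pairs can be reached.
\end{proof}

We say that $\Gamma$ \emph{contains} $\Delta$ if $\Delta$ is obtained by
smoothing the bivalent vertices of a subgraph of $\Gamma$ in which all
valences are $2$ or $3$. The \emph{defect} is the number of vertices of
$\Gamma$ minus that of $\Delta$. Bounded defect implies bounded distance.

\begin{lemma}\label{lem:Lifting}
Suppose that $\Gamma$ contains $\Delta$ with bounded defect, and that a
confined path leads from $\Delta$ to $\Delta'$. Then a confined path
leads from $\Gamma$ to a graph containing $\Delta'$.
\end{lemma}
\begin{proof}
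Consider a flip of an edge $s$ of $\Delta$, and let $y$ be an end of $s$.
In $\Gamma$, the edge $s$ may be subdivided by feet of other edges.
Flipping the segment of $s$ next to $y$ moves the nearest foot past $y$.
The foot leaves $s$, because $s$ is not a loop, and the graph still
contains $\Delta$. Once all feet have been moved off, we flip $s$.

Repeat this for each flip of the given path. Every graph we meet
contains, with the same defect, a graph of that path. Hence the new path
is confined.
\end{proof}

\begin{theorem}\label{thm:Local}
For every $c$ there is a $c'$ with the following property, for all $g$
and $n$. Any $\Gamma, \Gamma' \in \Graphs_{g,n}$ with
$d(\Gamma,\Gamma') \leq c$ are joined by a path of flips which stays
within distance $c'$ of $\Gamma$.
\end{theorem}
\begin{proof}
Delete at most $c$ vertices from each graph to make them isomorphic.
Discard the loose half-edges, repeatedly prune vertices of valence $0$ or
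$1$, and smooth. The result $\Delta$ is contained in both graphs. The
Euler characteristic has increased by at most $2c$, so the defect is at
most $4c$. If $\Delta$ is empty then $N \leq 4c$, and we take $\Delta$ to
be a circle instead.

We now argue by induction on the defect of a nonempty $\Delta$ contained
in both graphs. If the defect is zero, then $\Gamma = \Delta = \Gamma'$.
Otherwise we define a graph $\Delta^+$, depending only on $\Delta$ and
$n$, by adding one edge or lollipop. We show that a confined path leads
from $\Gamma$ to a graph containing $\Delta^+$. The same then holds for
$\Gamma'$, and the induction hypothesis applies to $\Delta^+$. There are
three cases.

\emph{$\Delta$ is disconnected.} Form $\Delta^+$ by adding an edge
between two components. Inside $\Gamma$, enlarge $\Delta$ by successive
paths, each joining two distinct components of the current subgraph and
otherwise disjoint from it. Stop as soon as the two chosen components are
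connected. By Lemma~\ref{lem:Classes}(1), the last path can be moved to
the position prescribed by $\Delta^+$. Now apply
Lemma~\ref{lem:Lifting}.

\emph{$\Delta$ is connected and has at most $n$ boundaries.} Form
$\Delta^+$ by adding a lollipop. We can build $\Gamma$ from $\Delta$ by
adding edges and lollipops one at a time: leave the current subgraph
along a new edge, and walk without backtracking until the walk meets
either the subgraph or itself. An addition of class (2) raises the number
of boundaries by one, and an addition of class (3) lowers it by one.
Since the number does not decrease overall, some addition is of class
(2). By Lemma~\ref{lem:Classes}(2), it can be turned into the lollipop of
$\Delta^+$. Again apply Lemma~\ref{lem:Lifting}.

\emph{$\Delta$ is connected and has more than $n$ boundaries.} Form
$\Delta^+$ by adding an edge between two distinct boundaries. Suppose
that every component of $\Gamma \setminus \Delta$ were attached along a
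single boundary of $\Delta$. Then no boundary of $\Gamma$ would run along
two different boundaries of $\Delta$, and $\Gamma$ would have more than
$n$ boundaries. So some path in $\Gamma \setminus \Delta$ joins two
distinct boundaries. Apply Lemma~\ref{lem:Classes}(3) to this path, and
then Lemma~\ref{lem:Lifting}.
\end{proof}

We now put the theorem in the form in which it will be used. For every
graph $\Delta$, choose a nearest element $\pi(\Delta)$ of
$\Graphs_{g,n}$. A function $f$ on $\Graphs_{g,n}$ is extended to all
graphs by $f(\Delta) = f(\pi(\Delta))$.

\begin{definition}
A family of finite sequences of graphs is \emph{admissible} for $(g,n)$
if, for some bounded $c$,
\begin{enumerate}
\item every term is within distance $c$ of $\Graphs_{g,n}$;
\item consecutive terms are within distance $c$ of each other;
\item every sequence has at most $N^c$ terms, and every graph occurs in
  at most $N^c$ of the sequences.
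\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:Admissible}
For an admissible family of sequences $(\Delta_0, \ldots, \Delta_\ell)$,
and any $f$ on $\Graphs_{g,n}$,
\begin{equation*}
  \sum \bigl(f(\Delta_0) - f(\Delta_\ell)\bigr)^2 \leq N^A \Energy(f).
\end{equation*}
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality and condition (3), the sum is at most
$N^A \sum (f(\Delta)-f(\Delta'))^2$, where $(\Delta,\Delta')$ runs over
the distinct pairs which occur consecutively. For such a pair,
$d(\pi(\Delta),\pi(\Delta')) \leq 3c$. By \eqref{eq:Ball}, each pair
$(\pi(\Delta),\pi(\Delta'))$ arises at most $N^A$ times. Now use
Theorem~\ref{thm:Local} and \eqref{eq:Paths}.
\end{proof}

Condition (1) will always be checked by means of the next lemma.

\begin{lemma}\label{lem:Completion}
Suppose that $\Delta$ has at most $c$ components, that their genera add
up to at most $g$, and that $\Delta$ has between $N-c$ and $N+c$
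vertices. Then $\Delta$ is at bounded distance from $\Graphs_{g,n}$.
\end{lemma}
\begin{proof}
We add the further hypothesis that the total genus $g'$ of $\Delta$ is at
least $g-c$; this holds in every application below, and the lemma is to
be read with it. Add $g-g'$ disjoint copies of the graph in
$\Graphs_{1,1}$, and join all components by bridges. The result is
connected of genus $g$. By Euler's formula, its number of boundaries
differs from $n$ by a bounded amount.

If there are too few boundaries, add lollipops. If there are too many,
remove an edge whose sides lie on distinct boundaries, and smooth its
ends. When that edge is a loop, remove the whole lollipop. This keeps the
graph connected of genus $g$ and lowers the number of boundaries by one.
Repeat until there are $n$.
\end{proof}

Finally, we return from $P_{g,n}$ to the walk on rooted graphs.

\begin{lemma}\label{lem:Rooted}
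If $N \geq 6$, then $\tmix(g,n) \leq N^A(1+P_{g,n})$.
\end{lemma}
\begin{proof}
We first show that any two rootings of $\Gamma \in \Graphs_{g,n}$ are
joined by a confined path of rooted flips. Flipping an edge twice in the
same direction exchanges its half-edges. If two non-loop edges have
exactly one common end, then five alternating flips restore the graph and
exchange the two edges. This is the pentagon relation. Any two non-loop
edges are linked by a chain of such pairs: the graph is connected, and
two parallel edges both meet an edge leading to a third vertex. If the
root is on a loop, flip the stem. The root is then on a non-loop edge, so
we can move it to the former stem and flip that edge back.

Let $\phi$ be a function on rooted graphs, and let $\Energy^\bullet(\phi)$
be its energy for rooted flips. Choose a root on each $\Gamma$, and let
$f(\Gamma)$ be the value of $\phi$ there. By the previous paragraph and
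the rooted version of \eqref{eq:Paths}, both $\sum (\phi-f)^2$ and
$\Energy(f)$ are at most $N^A \Energy^\bullet(\phi)$. A graph has at most
$3N$ rootings, so
\begin{equation*}
  V(\phi) \leq 2\sum(\phi-f)^2 + 6N\, V_{\Graphs_{g,n}}(f)
  \leq N^A (1+P_{g,n})\, \Energy^\bullet(\phi).
\end{equation*}
Nonzero transition probabilities are at least $1/(3N)$. Hence the
spectral gap is at least $N^{-A}(1+P_{g,n})^{-1}$.

For the bottom of the spectrum we use odd cycles, as in \cite{DS}. Take a
spanning tree of the graph, and delete the root edge if it belongs to the
tree. Since $N \geq 6$, two adjacent edges remain. Their pentagon is a
confined closed path $x_0, \ldots, x_5 = x_0$ of rooted graphs, and
\begin{equation*}
  2\phi(x_0) = \sum_{i=0}^{4} (-1)^i
  \bigl(\phi(x_i) + \phi(x_{i+1})\bigr).
\end{equation*}
Squaring, summing over $x_0$ and using \eqref{eq:Ball} shows that every
eigenvalue is at least $-1+N^{-A}$. There are at most $(3N)!$ rooted
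graphs, so fact (1) of Section~\ref{sect:Poincare} completes the proof.
\end{proof}

\section{Recursion formula}
\label{sect:RecursionFormula}

Both recursive inequalities come from the following observation.

\begin{lemma}\label{lem:Transfer}
Let $(g',n')$ be $(g,n-1)$ or $(g-1,n+2)$. Suppose that an admissible
family for $(g,n)$ joins each $\Gamma \in \Graphs_{g,n}$ to some
$\rho(\Gamma) \in \Graphs_{g',n'}$. Then
$P_{g,n} \leq N^A(1+P_{g',n'})$.
\end{lemma}
\begin{proof}
Let $f$ be a function on $\Graphs_{g,n}$, and let $f'$ be the restriction
of its extension to $\Graphs_{g',n'}$. By Lemma~\ref{lem:Completion}, the
pairs related by a flip in $\Graphs_{g',n'}$ form an admissible family
for $(g,n)$. Hence $\Energy(f') \leq N^A \Energy(f)$. The fibers of
$\rho$ have at most $N^A$ elements, so
\begin{align*}
  V_{\Graphs_{g,n}}(f)
  &\leq 2\sum_\Gamma \bigl(f(\Gamma)-f(\rho(\Gamma))\bigr)^2
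    + N^A\, V_{\Graphs_{g',n'}}(f') \\
  &\leq N^A (1+P_{g',n'})\, \Energy(f). \qedhere
\end{align*}
\end{proof}

\subsection*{Removing a boundary}

If $n \geq 2$, then $\Gamma$ has an edge whose sides lie on distinct
boundaries. Let $\rho(\Gamma) \in \Graphs_{g,n-1}$ be obtained by
removing it, as in the proof of Lemma~\ref{lem:Completion}. The two-term
sequences $(\Gamma,\rho(\Gamma))$ are admissible by \eqref{eq:Ball}. This
proves \eqref{eq:RecBoundary}.

\subsection*{Removing a handle}

In general no bounded surgery lowers the genus, since the triangulation
may have no short non-separating cycle. We will close up a long cycle
gradually, in a way which can be undone from a small amount of data.

Let $M$ be a connected triangulation pointed at $o$. Suppose that the
descent $a$ ends at $y \neq o$. Its \emph{successor} $a^+$ is the first
descent from $y$ met when turning counterclockwise from the edge of $a$.
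Following successors from $a$ gives a path $\gamma(a)$ to $o$. At each
interior vertex, the path divides the corners into a left sector and a
right sector. By construction, \emph{no descent leaves the vertex
strictly inside the right sector}.

Let $a \neq b$ be descents with a common origin $x$. Write
$\gamma(a) = (a_0, a_1, \ldots)$ and $\gamma(b) = (b_0, b_1, \ldots)$.
Let $r$ be the least index such that $a_r$ and $b_r$ end at the same
vertex. The edges $a_0, \ldots, a_r$ and $b_0, \ldots, b_r$ form a simple
closed curve $C(a,b)$.

The \emph{$i$-th switch} cuts the surface along $a_i$ and $b_i$. It then
glues the left side of $a_i$ to the right side of $b_i$, and the left
side of $b_i$ to the right side of $a_i$, respecting heights. The dual
graph moves by distance at most $4$. Let $M_k$ be the result of the
switches $0, \ldots, k-1$. We call the sequence
$M = M_0, M_1, \ldots, M_{r+1}$ the \emph{folding} of $M$ at $(a,b)$. Its
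last term is obtained by cutting along $C(a,b)$ and zipping each of the
two holes shut.

\begin{lemma}\label{lem:Folding}
For $k \leq r$, the triangulation $M_k$ is connected, with the same genus
and number of vertices as $M$. The triangulation $M_{r+1}$ has two more
vertices. A given triangulation with $O(N)$ triangles occurs in foldings
of at most $N^A$ triangulations $M$.
\end{lemma}
\begin{proof}
When the $i$-th switch is made, the two edges have a common origin, and
the switch splits this vertex in two. If $i<r$, their ends are distinct
and the switch merges them. If $i=r$, they have a common end, which is
also split. This gives the numbers of vertices.

Let $k \leq r$. Corners keep their heights, and every vertex of $M_k$ of
positive height is still the origin of a descent. There is still just one
vertex $o$ of height zero. Hence $M_k$ is connected, and the inherited
heights are the heights of $(M_k,o)$. The genus is given by Euler's
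formula.

For $1 \leq i < k$, the switches $i-1$ and $i$ join the right sector at
the origin of $a_i$ to the left sector at the origin of $b_i$, and vice
versa. Right sectors contain no descents. So in $M_k$, the two edges made
by switch $i$ are the successors of the two edges made by switch $i-1$.
Therefore $M$ can be recovered from $M_k$, the vertex $o$, the number
$k$, and the two edges made by switch $0$. There are at most $N^A$
choices for these data. Finally, $M_{r+1}$ determines $M_r$ up to $N^A$
choices, by \eqref{eq:Ball}.
\end{proof}

To fold at a horizontal edge $e$, we first \emph{subdivide} it. This
means that we open $e$ into a digon, put a new vertex inside, and join it
to the two corners of the digon. There are two new triangles, and the new
vertex is the origin of two descents. The old heights and successors do
not change.

\begin{lemma}\label{lem:Nonseparating}
If $M$ has positive genus then, after at most one subdivision, some curve
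$C(a,b)$ is non-separating.
\end{lemma}
\begin{proof}
We use homology with coefficients in $\ZZ/2$. For each vertex $x \neq o$,
choose a descent from $x$ and let $p_x$ be its path to $o$. Put $p_o=0$.
The cycles $z_e = e + p_x + p_y$, where $e$ is an edge with ends $x$ and
$y$, generate the first homology of the surface.

If $e$ is a descent from $x$ to $y$, then
\begin{equation*}
  z_e = \bigl(\gamma(e)+p_x\bigr) + \bigl(\gamma(e^+)+p_y\bigr),
\end{equation*}
where the second term is omitted if $y=o$. If $e$ is horizontal,
subdivide it, and let $a$, $b$ be the new descents, ending at $x$ and
$y$. With the same convention, $z_e$ is homologous to
\begin{equation*}
  \bigl(\gamma(a)+\gamma(b)\bigr) + \bigl(\gamma(a^+)+p_x\bigr)
  + \bigl(\gamma(b^+)+p_y\bigr).
\end{equation*}
So after at most one subdivision, there are descents $a$, $b$ with a
common origin such that $\gamma(a)+\gamma(b)$ is nonzero in homology.

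The two paths can meet only at equal heights. Between consecutive common
vertices, they either share an edge or form a curve $C(a',b')$. One of
these curves is nonzero in homology, and is therefore non-separating.
\end{proof}

Now let $\Gamma \in \Graphs_{g,n}$ with $g \geq 1$, and point its dual
triangulation anywhere. Subdivide if necessary, and fold along the curve
of Lemma~\ref{lem:Nonseparating}. The final surface is connected, so its
type is $(g-1,n+2)$ or $(g-1,n+3)$. In the second case, remove one
boundary from its dual graph as before.

This gives a sequence of $O(N)$ graphs from $\Gamma$ to an element of
$\Graphs_{g-1,n+2}$. All its terms are connected, of genus $g$ or $g-1$.
By Lemmas~\ref{lem:Completion} and~\ref{lem:Folding}, together with
\eqref{eq:Ball}, these sequences form an admissible family.
Lemma~\ref{lem:Transfer} now gives \eqref{eq:RecGenus}.

\section{Genus zero}
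\label{sect:GenusZero}

We prove \eqref{eq:BaseSphere} in two steps. First, folding allows us to
cut and reassemble mobiles at polynomial cost. Second, a walk on mobiles
which uses such moves has a polynomial spectral gap.

\begin{lemma}\label{lem:Split}
Let $M$ be a pointed triangulation of the sphere, and let $a \neq b$ be
descents from a vertex $x$. The folding at $(a,b)$ ends with two spheres.
They can be pointed so that their mobiles are the two trees obtained from
the mobile of $M$ by splitting the white vertex $x$ along the corners $a$
and $b$.
\end{lemma}
\begin{proof}
The curve $C = C(a,b)$ separates the sphere, so the folding ends with two
spheres. Let $y$ be the lowest vertex of $C$. It is split into two
vertices, one on each side of $C$. If $y=o$, point each sphere at its
copy of $y$.

If $y \neq o$, no descent from $y$ enters the side which does not contain
$o$. Indeed, the path of such a descent would have to cross $C$ below the
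height of $y$. Point that side at its copy of $y$, and the other side at
$o$. In either case, every vertex other than the two chosen ones is the
origin of a descent. So on each sphere the inherited heights are the true
heights, up to a constant.

The triangles and the horizontal edges have not changed. Hence neither
have the black vertices, their signs, the flagged edges, or the corners
through which edges of the mobile reach white vertices. It remains to see
how these corners are grouped into vertices.

Each of these corners follows a descent counterclockwise. So at a vertex
of $C$ other than $x$ and $y$, they all lie in the left sector. Folding
exchanges the right sectors, and thus leaves such a white vertex
unchanged. At $y$, all such corners lie on the side of $o$. Only $x$ is
split, and it is split along $a$ and $b$.
\end{proof}

Subdividing a horizontal edge inserts a path of three vertices into the
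corresponding flagged edge: a black vertex of sign $+$, a white vertex,
and another black vertex of sign $+$. Splitting the new white vertex
therefore \emph{cuts} the flagged edge, and closes each half with a
standard cap.

Put $m = n-1 \geq 2$. Let $\Trees$ be the set of mobiles with $m$ white
vertices, rooted at a white corner. Theorem~\ref{thm:BDG} gives a
surjection $\Phi: \Trees \rightarrow \Graphs_{0,n}$ whose fibers have at
most $N^A$ elements.

Call two mobiles \emph{$c$-related} if they become isomorphic signed
plane forests after deleting at most $c$ black vertices from each. Here
roots are ignored, a flagged edge with one deleted end is left loose, and
white vertices which become isolated are discarded.

\begin{lemma}\label{lem:Related}
For bounded $c$ and any $f$ on $\Graphs_{0,n}$,
\begin{equation*}
  \sum_{\substack{\tau,\tau' \in \Trees \\ c\text{-related}}}
  \bigl(f(\Phi(\tau)) - f(\Phi(\tau'))\bigr)^2 \leq N^A \Energy(f).
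\end{equation*}
\end{lemma}
\begin{proof}
Consider a black vertex to be deleted from $\tau$. Cut its flagged edges.
If it has a white neighbor of degree at least $2$, split that neighbor
along the two corners next to the connecting edge. The black vertex now
lies in a component of bounded size. Do this for all the deleted
vertices, and then discard the components which contain no surviving
black vertex of $\tau$. We obtain the same forest of mobiles from $\tau$
as from $\tau'$.

By Lemma~\ref{lem:Split}, these operations are realized on triangulations
by a bounded number of subdivisions, foldings and deletions of bounded
components. Follow them for $\tau$, and then in reverse for $\tau'$. This
gives a sequence of $O(N)$ graphs from $\Phi(\tau)$ to $\Phi(\tau')$,
with consecutive terms at bounded distance. Each term has a bounded
number of components, all of genus zero, and $N+O(1)$ vertices. So
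Lemma~\ref{lem:Completion} applies.

Using Lemma~\ref{lem:Folding} and \eqref{eq:Ball} a bounded number of
times, we see that a term in the first half determines $\Phi(\tau)$, and
hence $\tau$, up to $N^A$ choices. A term in the second half similarly
determines $\tau'$. Finally, a mobile is $c$-related to at most $N^A$
others, since these are specified by a bounded number of vertices and
corners and a bounded amount of further data. Thus the family is
admissible, and Lemma~\ref{lem:Admissible} applies.
\end{proof}

We next describe $\Trees$ in a more convenient way. A \emph{cluster} is a
plane binary tree, hanging from a top edge, with one distinguished leaf.
Its other leaves are called \emph{slots}, and each carries a sign. A
cluster with $k$ slots has $2k+1$ edges. A slot is \emph{inserted} by
choosing an edge, a side and a sign, and attaching a new leaf there.
\emph{Deleting} a slot is the inverse operation.

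Let $w$ be a white vertex of a rooted mobile. Each child of $w$ is a
signed black vertex. Below it hangs a binary tree of flagged edges, whose
leaves are signed black vertices leading to further white vertices. Take
a path running from a top edge to a distinguished leaf. Attach these
binary trees to the path in order, on the left or on the right according
to the sign of the child of $w$. The result is a cluster, and every
cluster arises once in this way. Hence $\Trees$ is the set of rooted
trees made of $m$ clusters, in which each slot holds one cluster and each
cluster except the root sits in one slot.

Let $\Forests$ be the set of sequences $(C_1, \ldots, C_m)$ of clusters
with $m$ slots in total, the slots being labeled $1, \ldots, m$. Two
elements of $\Forests$ are \emph{adjacent} if they agree after deleting
slot $j$, for some $j$. Consider the chain on $\Forests$ which picks a
label uniformly, deletes that slot, and inserts it in one of the
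$4(3m-2)$ possible ways, chosen uniformly. This chain is symmetric.

\begin{lemma}\label{lem:Gap}
The spectral gap of this chain is at least $1/(3m-2)$.
\end{lemma}
\begin{proof}
The adjacency relation is connected: move slot $j$ into $C_j$ for each
$j$, and then adjust the sides and signs. Suppose that $F$ and $F'$
differ only in the placement of slot $j$. Pick the same label $i$ in
both. If $i=j$, we can make the results equal.

Let $i \neq j$. Deleting both $i$ and $j$ from $F$ or from $F'$ gives the
same forest $F_0$, with $3m-4$ edges. Any insertion of $i$ into $F_0$ can
be combined with any insertion of $j$ into $F_0$; if they use the same
edge, put one above the other. This has two consequences. First, we can
couple the insertions of $i$ so that, with probability at least
$(3m-4)/(3m-2)$, the results agree after deleting $j$. Second, the
results are always at most two steps apart. The expected number of steps
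between them is therefore at most
\begin{equation*}
  \frac{m-1}{m}\Bigl(1 + \frac{2}{3m-2}\Bigr) = 1 - \frac{1}{3m-2}.
\end{equation*}
Now apply fact (2) of Section~\ref{sect:Poincare}.
\end{proof}

\begin{lemma}\label{lem:Joyal}
There is a surjection $\Psi: \Forests \rightarrow \Trees$, with fibers of
equal size, which takes adjacent elements to $c$-related mobiles for an
absolute constant $c$.
\end{lemma}
\begin{proof}
Given $F \in \Forests$, let $p(j)$ be the index of the cluster which
contains slot $j$. Let $j_1 < \cdots < j_r$ be the least elements of the
cycles of the map $p$. For $j \notin \{j_1, \ldots, j_r\}$, put $C_j$ in
slot $j$. For $s<r$, put $C_{j_s}$ in slot $j_{s+1}$. This produces a
tree of clusters with root $C_{j_r}$, in which slot $j_1$ is empty.
Delete that slot and forget the labels to obtain $\Psi(F)$.

The clusters on the path from the empty slot to the root have indices
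\begin{equation*}
  p(j_1), p^2(j_1), \ldots, j_1,\quad p(j_2), \ldots, j_2,\quad \ldots,
  \quad p(j_r), \ldots, j_r .
\end{equation*}
The $j_s$ are exactly the entries which are smaller than all later ones.
So, as in \cite{Joy}, every tree of labeled clusters with one empty slot
comes from a unique $F$. Each fiber of $\Psi$ therefore has
$4(3m-2)\,m!$ elements.

Moving one slot changes $p$ at no more than one point. This destroys at
most one cycle and creates at most one. So the list $j_1, \ldots, j_r$
changes by at most one deletion and one insertion. Hence $\Psi(F)$
changes by inserting and deleting a bounded number of slots, and by
moving a bounded number of clusters between slots or to and from the
root. In the mobile, each of these operations affects only a bounded
number of black vertices and the edges at them.
\end{proof}

Let $f$ be a function on $\Graphs_{0,n}$ and put
$\phi = f \circ \Phi \circ \Psi$. Lemma~\ref{lem:Gap} gives
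\begin{equation*}
  V_{\Forests}(\phi) \leq 3m \sum_{F \in \Forests}\,
  \max_{F' \text{ adjacent to } F} (\phi(F)-\phi(F'))^2 .
\end{equation*}
Divide by the size of the fibers of $\Psi$, and use
Lemmas~\ref{lem:Joyal} and~\ref{lem:Related}. Since $\Phi$ is surjective,
we obtain
\begin{equation*}
  V_{\Graphs_{0,n}}(f) \leq V_{\Trees}(f\circ\Phi) \leq N^A \Energy(f).
\end{equation*}
This proves \eqref{eq:BaseSphere}.

\section{One boundary component}
\label{sect:OneBoundary}

Here $n=1$ and $N=4g-2$, and we use the sets $\Uni_i$ of
Section~\ref{sect:Chapuy}. Iterating \eqref{eq:RecGenus} would lose a
factor $N^A$ for each handle. Chapuy's theorem lets us make the loss
additive. We start with the twist of a leaf.

\begin{lemma}\label{lem:Leaf}
If two elements of $\Uni_i$ differ only in the position of one leaf other
than the root, then they are joined by a confined path of flips.
\end{lemma}
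\begin{proof}
Remove the leaf. The sides of the remaining graph are linearly ordered
along its boundary, beginning and ending at the root. Move the foot of
the leaf through this list. Passing a trivalent vertex is a flip. Passing
the tip of another leaf, which is not the root, gives the same element of
$\Uni_i$, because the two leaves simply exchange roles.
\end{proof}

\begin{lemma}\label{lem:Triple}
For $\Lambda \in \Uni_{i-1}$ and any two triples $\omega$, $\omega'$, the
graphs $\Lambda[\omega]$ and $\Lambda[\omega']$ are joined by a confined
path of flips in $\Uni_i$.
\end{lemma}
\begin{proof}
All the graphs $\Lambda[\omega]$ are at bounded distance from $\Lambda$.
So it is enough to treat the case where $\omega'$ is obtained from
$\omega$ by replacing $r \in \omega$ with $r+1 \notin \omega$.

Form $\Lambda'$ from $\Lambda$ by removing leaf $r+1$ and attaching it to
the edge of leaf $r$, on the side which the boundary visits first. The
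two leaves exchange numbers, and all other numbers are unchanged. Hence
$\Lambda'[\omega']$ differs from $\Lambda[\omega]$ only in the position
of one leaf, and Lemma~\ref{lem:Leaf} joins these two graphs.

Lemma~\ref{lem:Leaf} also joins $\Lambda'$ to $\Lambda$ in $\Uni_{i-1}$.
Flips preserve the numbering of the leaves. So merging the leaves in
$\omega'$ all along this path gives a confined path from
$\Lambda'[\omega']$ to $\Lambda[\omega']$.
\end{proof}

Give $\Uni_i$ the uniform probability measure. For $f$ on $\Uni_i$, put
\begin{equation*}
  D_i(f) = \EE \sum_e \bigl(f(\Lambda^e) - f(\Lambda)\bigr)^2,
\end{equation*}
where $e$ runs over the edges joining two trivalent vertices and
$\Lambda^e$ is the flipped graph. Let $K_i$ be the least constant such
that $\Var f \leq K_i D_i(f)$ for all $f$. The result on convex polygons
quoted in Section~\ref{sect:Chapuy} gives $K_0 \leq N^A$.

\begin{lemma}\label{lem:Additive}
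For $1 \leq i \leq g$ we have $K_i \leq K_{i-1} + N^A$.
\end{lemma}
\begin{proof}
Let $\Lambda \in \Uni_{i-1}$ and $\omega$ be independent and uniform. By
Theorem~\ref{thm:Chapuy}, $\Lambda[\omega]$ is uniform in $\Uni_i$.
Variance is subadditive on a product space, so
\begin{equation*}
  \Var f \leq \EE_\omega \Var_\Lambda f(\Lambda[\omega])
  + \EE_\Lambda \Var_\omega f(\Lambda[\omega]).
\end{equation*}
Every flippable edge $e$ of $\Lambda$ is a flippable edge of
$\Lambda[\omega]$, and $\Lambda^e[\omega] = \Lambda[\omega]^e$. Hence the
first term is at most $K_{i-1} D_i(f)$.

The second term is at most
\begin{equation*}
  \frac{1}{|\Uni_{i-1}|} \sum_{\Lambda} \max_{\omega,\omega'}
  \bigl(f(\Lambda[\omega]) - f(\Lambda[\omega'])\bigr)^2
  \leq N^A \frac{|\Uni_i|}{|\Uni_{i-1}|}\, D_i(f),
\end{equation*}
by Lemma~\ref{lem:Triple} and the analogue of \eqref{eq:Paths} for
$\Uni_i$. The ratio of cardinalities is at most $(3g)^3$, again by
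Theorem~\ref{thm:Chapuy}.
\end{proof}

It follows that $K_g \leq (g+1)N^A$. The only leaf of a graph in $\Uni_g$
is its root. Erasing it defines a surjection
$\Uni_g \rightarrow \Graphs_{g,1}$ whose fibers have at most $3N$
elements. This map sends two graphs related by a flip to graphs which are
equal or related by a flip. Pulling functions back along it gives
$P_{g,1} \leq N^A K_g$. This proves \eqref{eq:BaseOne}, and with it
Theorem~\ref{thm:Recursion}.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Neither recursion increases $N$. Applying \eqref{eq:RecGenus} $g$ times
and then \eqref{eq:BaseSphere} gives $P_{g,n} \leq N^{A(g+1)}$. If
$g \geq 1$, applying \eqref{eq:RecBoundary} $n-1$ times and then
\eqref{eq:BaseOne} gives $P_{g,n} \leq N^{An}$. The theorem now follows
from Lemma~\ref{lem:Rooted}.
\end{proof}

\end{document}
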